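\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title{The TAP iteration for the Sherrington--Kirkpatrick model at fixed system size: convergence up to the AT line and instability beyond it}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

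The TAP equations \cite{TAP} are a closed nonlinear system for the local magnetizations of the Sherrington--Kirkpatrick model. This paper is about the iteration that Bolthausen \cite{Bo1} introduced to solve them.

Fix $\beta,h>0$. Let $g$ be a symmetric $N\times N$ matrix with zero diagonal whose entries $g_{ij}$, $i<j$, are independent centered Gaussians of variance $1/N$. The Gibbs measure on $\{-1,1\}^N$ has weights proportional to $\exp(\beta\sum_{i<j}g_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i)$. Let $Z$ be a standard Gaussian and let $q$ be the unique solution of $q=E\tanh^2(h+\beta\sqrt qZ)$, see \cite[Proposition 1.3.8]{Ta}. As in \cite{Bo1}, we take the TAP equations in the form
\begin{equation}\label{TAP}
m_i=\tanh\Big(h+\beta\sum\nolimits_jg_{ij}m_j-\beta^2(1-q)m_i\Big),\qquad i\le N.
\end{equation}
The de Almeida--Thouless (AT) line \cite{AT} is the curve $a=1$, where
\[
a=\beta^2E\cosh^{-4}(h+\beta\sqrt qZ).
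\]
Bolthausen proved that for $a\le1$ his iterates $m^{(k)}$ satisfy
\begin{equation}\label{old}
\lim_{k,k'\to\infty}\limsup_{N\to\infty}\frac1N\sum_i\E\big(m^{(k)}_i-m^{(k')}_i\big)^2=0,
\end{equation}
with an exponential rate if $a<1$. Here $N\to\infty$ comes first. So \eqref{old} does not say that the iteration converges for a given matrix $g$, and it does not produce a solution of \eqref{TAP}.

Later work on approximate message passing allows $k$ to grow with $N$. Rush and Venkataramanan \cite{RV} reach $k=o(\log N/\log\log N)$ in linear regression, and Li and Wei \cite{LW} reach $k=N/\mathrm{polylog}\,N$ in spiked models. The closest result for $k\to\infty$ at fixed $N$ is that of Celentano, Fan and Mei \cite{CFM} on $\mathbb Z_2$-synchronization. They prove linear stability of the fixed point above the recovery threshold, and convergence of the iteration when the signal is sufficiently strong. The Hessian of the TAP free energy near the iterates is studied in \cite{Ce,GSS}. For $\beta<1$ and the random fields arising in stochastic localization, uniqueness of the TAP solution is obtained in \cite{OA}; see the account in \cite{DHMR}. On the side of the Gibbs measure, Lopatto \cite{Lo} proved replica symmetry for $a\le1$, and Kusuoka and Nakajima \cite{KN} proved overlap concentration for $a<1$. By a theorem of Chen and Tang \cite{CT}, the latter implies that $m^{(k)}$ approximates the magnetizations, again with $N\to\infty$ first.

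We determine the behavior at fixed $N$ on both sides of the AT line. If $a<1$, then outside an event of exponentially small probability the iteration converges, at an explicit exponential rate that does not depend on $N$. Its limit is the only stable solution of \eqref{TAP}, and its unnormalized Euclidean distance from the vector of magnetizations is bounded in probability. If $a>1$, then \eqref{TAP} has no stable solution at all, and the iteration fails to converge from almost every starting point. We do not decide convergence on the line itself; see Remark \ref{rem}.

We close the section with notation. For $x,y\in\R^N$ put $\ip{x,y}=N^{-1}\sum_ix_iy_i$, $\|x\|^2=\ip{x,x}$ and $x\otimes y=N^{-1}xy^T$. For matrices, $\|\cdot\|$ is the operator norm and $\tr$ is the normalized trace. Functions act on vectors coordinatewise. A GOE matrix is obtained from $g$ by adding an independent Gaussian diagonal of variance $2/N$. The centered normal law of variance $Q$ is $\gamma_Q$, and its density is $\varphi_Q$.

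An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-Ce^{-N/C}$. Constants may depend on $\beta,h$ and on other fixed parameters, but never on $N$. For random numbers, vectors or matrices, $U\simeq V$ means that for each $\eps>0$ we have $\|U-V\|\le\eps$ w.o.p. For example, $\|g\|\simeq2$, and a GOE matrix changes by $\simeq0$ when its diagonal is deleted.

\section{The iteration and its stable fixed points}

Put $f(x)=\tanh(h+\beta x)$, $\Phi(Q)=Ef(\sqrt QZ)^2$ and $X=\sqrt qZ$. Then $a=Ef'(X)^2$, and we set
\[
b=\beta(1-q)=Ef'(X),\qquad \theta=\Phi'(q)=E(ff')'(X).
\]
Bolthausen's iteration is $m^{(0)}=0$, $m^{(1)}=\sqrt q\,\mathbf 1$,
\[
x^{(k+1)}=gm^{(k)}-bm^{(k-1)},\qquad m^{(k+1)}=f(x^{(k+1)}).
\]
Thus $z_k=(m^{(k)},m^{(k-1)})$ is an orbit of the map $T(m,m')=(f(gm-bm'),m)$ on $\R^{2N}$. The Jacobian of $T$ is
\[
\cA(D)=\begin{pmatrix}Dg&-bD\\ I&0\end{pmatrix},\qquad D=\diag f'(gm-bm').
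\]
The fixed points of $T$ are the pairs $(m,m)$ with $m$ a solution of \eqref{TAP}. We call a solution \emph{stable} if the Jacobian there has spectral radius at most $1$. With $\theta_-=\max(-\theta,0)$, define
\[
\lambda_*=\max\Big(\sqrt a,\ \theta_-+\sqrt{\theta_-^2+a\theta_-}\Big).
\]
Lemma \ref{scalar} shows that $b<1$ and $-1/3<\theta<a$. Hence $\lambda_*<1$ whenever $a<1$, and $\lambda_*=\sqrt a$ in a neighborhood of the AT line.

\begin{theorem}\label{main}
Let $\beta,h>0$.
\begin{enumerate}
\item[a)] Let $a<1$ and $\lambda_*<\lambda<1$. There are $C,r>0$ such that, w.o.p., the limit $m^{(\infty)}=\lim_km^{(k)}$ exists, is the only stable solution of \eqref{TAP}, and satisfies
\begin{align}
\|m^{(k)}-m^{(\infty)}\|&\le C\lambda^k&&\text{for all }k\ge0,\label{rate}\\
\|m-m^{(\infty)}\|&\le C\|m-f(gm-bm)\|&&\text{whenever }\|m-m^{(\infty)}\|\le r.\label{resid}
\end{align}
\item[b)] Let $a>1$. W.o.p., \eqref{TAP} has no stable solution, and the set of $z\in\R^{2N}$ for which $T^kz$ converges has Lebesgue measure zero.
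\item[c)] Let $a=1$ and $\eps>0$. For each sufficiently large $k$, w.o.p.\ every stable solution lies within distance $\eps$ of $m^{(k)}$.
\end{enumerate}
\end{theorem}

In particular, for $a<1$ we have $\E\sup_{k'\ge k}\|m^{(k')}-m^{(k)}\|^2\le C\lambda^{2k}+Ce^{-N/C}$ for all $k$ and $N$. Write $\ip{\sigma}$ for the vector of Gibbs means.

\begin{corollary}\label{gibbs}
If $a<1$, then $\sum_{i\le N}(\ip{\sigma_i}-m_i^{(\infty)})^2$ is bounded in probability as $N\to\infty$.
\end{corollary}

We recall some facts from \cite[Section 2]{Bo1}. For $0\le t\le q$ let $\psi(t)=Ef(X)f(X')$, where $X,X'$ are jointly Gaussian with variance $q$ and covariance $t$. Then $\psi$ is increasing and convex, $\psi(q)=q$ and $\psi'(q)=a$. The sequence $\rho_1=\sqrt qEf(X)$, $\rho_{k+1}=\psi(\rho_k)$ is positive, increasing and smaller than $q$. It tends to $q$ exactly when $a\le1$. Finally,
\begin{equation}\label{SE}
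\|m^{(k')}-m^{(k)}\|^2\simeq2(q-\rho_k),\qquad 1\le k<k'.
\end{equation}

\begin{remark}\label{rem}
If $a\le1$, then $(q-\rho_{k+1})/(q-\rho_k)\to a$. So by \eqref{SE}, the bound \eqref{rate} is false for $\lambda<\sqrt a$ when $a<1$, and for every $\lambda<1$ when $a\ge1$. The range $a<1$ in a) is therefore exact, and the rate is optimal whenever $\lambda_*=\sqrt a$. We do not prove optimality of the rate when $\lambda_*>\sqrt a$. Nor do we know whether the iteration converges at fixed $N$ when $a=1$, or whether the null set in b) avoids the particular point $z_1$.
\end{remark}

The theorem rests on two propositions. The difficulty in a) is that $\cA(D)$ is not normal, and that a perturbation of $z$ which is small in $\|\cdot\|$ can change some entries of $D$ by order one. A bound on the spectral radius is then of little use. We bound products of Jacobians instead, uniformly over such changes.

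\begin{proposition}\label{contr}
Let $a<1$ and $\lambda_*<\lambda<1$. There are $\delta>0$ and an integer $n$ with $\lambda^n\le1/2$ such that, for each sufficiently large $K$, w.o.p.
\[
\|\cA(D_n)\cdots\cA(D_1)\|\le\lambda^n
\]
simultaneously for all $D_k=\diag d_k$ with $d_k\in[0,\beta]^N$ and $\|d_k-f'(x^{(K+1)})\|\le\delta$.
\end{proposition}

\begin{proposition}\label{count}
If $a>1$, then w.o.p.\ there is no stable solution. If $a\le1$, $k\ge1$ and $\eps>0$, then w.o.p.\ every stable solution $m$ satisfies $\|m-m^{(k)}\|^2\le2(q-\rho_k)+\eps$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} from the two propositions]
a) Work on $\{\|g\|\le3\}$, where $T$ and $(m,m')\mapsto f'(gm-bm')$ have Lipschitz constants independent of $N$. By \eqref{SE}, w.o.p.\ $\|Tz_K-z_K\|\le\eps_K$, where $\eps_K\to0$. For $z$ in the ball $B$ of radius $4r$ around $z_K$, and $j\le n$, we get $\|T^jz-z_K\|\le C_n(r+\eps_K)$. Choose first $r$ small and then $K$ large. By Proposition \ref{contr} and the chain rule, $T^n$ is $\lambda^n$-Lipschitz on $B$. It moves the center by at most $C_n\eps_K$.

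For $K$ large, $T^n$ therefore maps $B$ into itself. It has a unique fixed point $z_\infty\in B$, and $\|z_\infty-z_K\|\le2C_n\eps_K\le r$. Enlarging $K$ if necessary, $Tz_\infty\in B$. As this point is also fixed by $T^n$, we have $Tz_\infty=z_\infty$. So $z_\infty=(m^{(\infty)},m^{(\infty)})$, where $m^{(\infty)}$ is a stable solution, and \eqref{rate} follows. For $z\in B$,
\[
\|z-z_\infty\|\le2\|T^nz-z\|\le C\|Tz-z\|,
\]
which gives \eqref{resid}. Proposition \ref{count} with $k$ large, together with \eqref{rate}, places every stable solution within distance $r$ of $m^{(\infty)}$. By \eqref{resid} it equals $m^{(\infty)}$.

b) The first claim is Proposition \ref{count}. The second follows by a standard argument, see \cite{Lee}. The map $T$ is a local diffeomorphism, so preimages of null sets are null. By the center-stable manifold theorem, each unstable fixed point has a neighborhood in which the points whose forward orbit never leaves form a null set. Countably many such neighborhoods cover all fixed points, and a convergent orbit eventually stays in one of them.

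c) This follows from Proposition \ref{count}, since $\rho_k\to q$.
\end{proof}

\section{A decomposition of the interaction matrix}

The next lemma is a version of the conditioning argument of \cite{Bo1,Bo2}. We include the proof because we also need a variant of it. Let $R_{kk}=q$ and $R_{jk}=\rho_{\min(j,k)}$ for $j\ne k$. This is a Brownian covariance plus a positive diagonal, so it is positive definite. Let $(\alpha_{ks})$ be its lower triangular Cholesky factor.

\begin{lemma}\label{decomp}
Fix $K$. One can realize $g$ together with independent standard Gaussian vectors $\xi^1,\dots,\xi^K$, orthonormal vectors $\phi^1,\dots,\phi^K$ that are functions of the $\xi^s$, and a GOE matrix $G$ independent of the $\xi^s$, so that the following holds. With $L=\sum_s\xi^s\otimes\phi^s$ and $P=I-\sum_s\phi^s\otimes\phi^s$,
\[
g\simeq L+L^T+PGP,\qquad m^{(k)}\simeq\sum_s\alpha_{ks}\phi^s,\qquad x^{(k+1)}\simeq\sum_s\alpha_{ks}\xi^s\qquad(1\le k\le K).
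\]
\end{lemma}

\begin{proof}
Put $\hat x^{k+1}=\sum_s\alpha_{ks}\xi^s$, $\hat m^0=0$, $\hat m^1=\sqrt q\,\mathbf1$ and $\hat m^{k+1}=f(\hat x^{k+1})$. Obtain $\phi^1,\dots,\phi^K$ from $\hat m^1,\dots,\hat m^K$ by the Gram--Schmidt procedure, with a fixed rule in case of linear dependence. Then $\phi^s$ depends only on $\xi^1,\dots,\xi^{s-1}$.

Let $P_s$ be the projection orthogonal to $\phi^1,\dots,\phi^s$. Given $\xi^1,\dots,\xi^{s-1}$, orthogonal invariance shows that $P_{s-1}GP_{s-1}$ has the law of
\[
(P_s\xi^s)\otimes\phi^s+\phi^s\otimes(P_s\xi^s)+\sqrt{2/N}\,\zeta_s\,\phi^s\otimes\phi^s+P_sGP_s,
\]
where $\zeta_s$ is an independent standard Gaussian. Substituting for $s=1,\dots,K$ produces a GOE matrix, and we let $g$ be its off-diagonal part. Since $P_s\xi^s\simeq\xi^s$, the first claim follows.

The coordinates of $(\xi^s,\hat m^k)_{s,k}$ are i.i.d. The law of large numbers and the recursion for $\rho_k$ give $\ip{\hat m^j,\hat m^k}\simeq R_{jk}$. Hence $\hat m^k\simeq\sum_s\alpha_{ks}\phi^s$ and $L\hat m^k\simeq\hat x^{k+1}$. Gaussian integration by parts gives $\ip{\xi^s,\hat m^k}\simeq b\alpha_{k-1,s}$, where $\alpha_{0s}=0$. Hence $L^T\hat m^k\simeq b\hat m^{k-1}$. As $P\hat m^k=0$, we obtain $g\hat m^k-b\hat m^{k-1}\simeq\hat x^{k+1}$. By induction, $m^{(k)}\simeq\hat m^k$ and $x^{(k+1)}\simeq\hat x^{k+1}$.
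\end{proof}

The variant says that the iteration finds a solution which has been planted. This way of identifying solutions is used by Huang \cite{Hu} for the perceptron. For fixed $m$, the Gaussian vector $gm$ has covariance
\begin{equation}\label{Sigma}
\Sigma=\|m\|^2I+m\otimes m-2N^{-1}\diag(m_i^2).
\end{equation}

\begin{lemma}\label{planted}
Let $x$ have law $\gamma_q^{\otimes N}$ and put $m=f(x)$. Given $x$, let $g$ have the law of the interaction matrix conditioned on $gm=x+bm$. Then $\|m-m^{(k)}\|^2\simeq2(q-\rho_k)$ for each $k\ge1$.
\end{lemma}

\begin{proof}
Put $y=x+bm$. Then $\|m\|^2\simeq q$ and $\ip{y,m}\simeq2bq$. The conditioned matrix is the off-diagonal part of $g'+w\otimes m+m\otimes w$, where $g'$ is unconditioned and $w=\Sigma^{-1}(y-g'm)$. Up to $\simeq$ we may keep the diagonal, replace $g'$ by a GOE matrix, and drop the last term of \eqref{Sigma}. The result is a GOE matrix conditioned to map $m$ to $y$, namely
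\[
P_*GP_*+\frac{y\otimes m+m\otimes y}{\|m\|^2}-\frac{\ip{y,m}}{\|m\|^4}\,m\otimes m\ \simeq\ P_*GP_*+\xi^*\otimes\phi^*+\phi^*\otimes\xi^*.
\]
Here $\xi^*=x/\sqrt q$, $\phi^*=m/\|m\|$ and $P_*=I-\phi^*\otimes\phi^*$.

Now repeat the previous proof with $K=k$ and an extra index $*$ placed first. Take $\hat m^*=m$, $R_{**}=q$ and $R_{*j}=\rho_j$. The enlarged matrix is a permutation of $(R_{ij})_{i,j\le k+1}$, so it is positive definite. We have $\ip{m,\hat m^1}\simeq\rho_1$. Also $x_i$ and $\hat x^{j+1}_i$ have covariance $\rho_j$, so $\ip{m,\hat m^{j+1}}\simeq\psi(\rho_j)=\rho_{j+1}$. The Gram matrix is thus again $\simeq R$, and the rest of the proof is unchanged. It gives $m^{(k)}\simeq\hat m^k$, and so $\ip{m,m^{(k)}}\simeq\rho_k$.
\end{proof}

\section{Proof of Proposition \ref{contr}}

We replace $G$ by a semicircular operator, for which the linearized recursion can be solved. Let $\mathcal H=\bigoplus_{j\ge1}L^2(M_N,\tr)^{\otimes j}$. Let the $N\times N$ matrices act on $\mathcal H$ by left multiplication on the first factor, and let $\ell_0v=I\otimes v$ (Hilbert space tensor product). For every matrix $B$,
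\begin{equation}\label{fock}
\ell_0^*B\ell_0=\tr B,\qquad\text{and so}\qquad\|B\ell_0\|^2=\tr B^*B.
\end{equation}
In the state $\tau$ given by the vector $I$ of the first summand, $\mathsf s=\ell_0+\ell_0^*$ is standard semicircular and free from $M_N$, see \cite{Sh}.

We use the strong asymptotic freeness theorem of Fan, Sun and Wang \cite[Theorem 4.2]{FSW}. Let $\mathcal P$ be a fixed self-adjoint $*$-polynomial, and let $B$ be a tuple of deterministic matrices with norms bounded in $N$. Then for each $\eps>0$, almost surely for large $N$, the spectrum of $\mathcal P(G,B)$ lies within $\eps$ of that of $\mathcal P(\mathsf s,B)$.

\begin{lemma}\label{strong}
Fix a $*$-polynomial $\mathcal P$ and $C_1,\eps>0$. There is $c>0$ such that, for all large $N$ and all tuples $B$ of matrices of norm at most $C_1$,
\[
\mathbb P\big(\|G\|\le3,\ \|\mathcal P(G,B)\|>\|\mathcal P(\mathsf s,B)\|+\eps\big)\le e^{-cN}.
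\]
\end{lemma}

\begin{proof}
Apply the cited theorem to $\mathcal P^*\mathcal P$. It holds for every sequence of tuples, so the probability, with $\eps/2$ in place of $\eps$, tends to $0$ uniformly in $B$. On $\{\|G\|\le3\}$ the function $G\mapsto\|\mathcal P(G,B)\|$ is Lipschitz for the Hilbert--Schmidt norm, with a constant depending only on $\mathcal P$ and $C_1$. Apply Gaussian concentration around the median to a Lipschitz extension.
\end{proof}

From $f''=-2\beta ff'$ we get
\[
Ef'''(X)=-2\beta\theta,\qquad c_0:=E(f^2f')(X)=(a-\theta)/(2\beta).
\]
Put also $c_1=E(f'^2)''(X)$.

\begin{lemma}\label{algebra}
Let $a<1$ and $\lambda_1>\lambda_*$. There is $C_0$ such that for each $n$ there is $\eta>0$ with the following property. Let $\ell,W,M,D,D_1,\dots,D_n$ be Hilbert space operators of norm at most $6+\beta$, all but $\ell$ self-adjoint. Suppose that, up to errors of norm at most $\eta$,
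\begin{equation}\label{rel}
\begin{gathered}
W=\ell+\ell^*,\qquad \ell^*D\ell=b-2\beta\theta M,\qquad \ell^*D^2\ell=a+c_1M,\\
MD\ell=\theta M,\qquad MDM=c_0M,\qquad D_k\ell=D\ell,\qquad D_kM=DM.
\end{gathered}
\end{equation}
Then every solution of $v_{k+1}=D_k(Wv_k-bv_{k-1})$, $1\le k\le n$, satisfies
\[
\|v_n\|+\|v_{n+1}\|\le C_0\lambda_1^n(\|v_0\|+\|v_1\|).
\]
\end{lemma}

\begin{proof}
Normalize $\|v_0\|+\|v_1\|=1$. The errors in \eqref{rel} change each identity below by at most $C(n)\eta$, so it suffices to treat $\eta=0$. Put $U=D\ell$. Then
\[
(U^*)^{k+1}U^{k+1}=a(U^*)^kU^k+c_1\theta^{2k}M.
\]
As $|\theta|\le\lambda_*$ and $a\le\lambda_*^2$, this gives $\|U^k\|^2\le C(k+1)\lambda_*^{2k}$. With $w_k=\ell^*v_k-bv_{k-1}$ the recursion becomes
\begin{equation}\label{vw}
v_{k+1}=Uv_k+D_kw_k,\qquad w_{k+1}=U^*w_k-2\beta\theta Mv_k.
\end{equation}
Since $U^*M=\theta M$, we have $w_k=(U^*)^{k-1}w_1+Ms_k$, where $s_1=0$ and $s_{k+1}=\theta s_k-2\beta\theta v_k$. Therefore
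\[
\binom{Mv_{k+1}}{Ms_{k+1}}=\begin{pmatrix}\theta&c_0\\-2\beta\theta&\theta\end{pmatrix}\binom{Mv_k}{Ms_k}+\binom{MD(U^*)^{k-1}w_1}{0}.
\]
The $2\times2$ matrix has characteristic polynomial $\lambda^2-2\theta\lambda+a\theta$. The largest modulus of a root is $\sqrt{a\theta}\le a$ if $\theta\ge0$, and $\theta_-+\sqrt{\theta_-^2+a\theta_-}$ otherwise. In both cases it is at most $\lambda_*$. So $\|Ms_k\|$, then $\|w_k\|$, and by \eqref{vw} finally $\|v_k\|$, are bounded by $\lambda_*^k$ times a fixed polynomial in $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contr}]
Fix $\lambda_1\in(\lambda_*,\lambda)$. Choose $n$ with $8C_0\lambda_1^n\le\lambda^n\le1/2$, and take $\eta$ from Lemma \ref{algebra}. In the setting of Lemma \ref{decomp} put
\begin{gather*}
x=\sum_s\alpha_{Ks}\xi^s,\qquad m=f(x),\qquad \bar m=\sum_s\alpha_{Ks}\phi^s,\qquad d=f'(x),\\
D=\diag d,\qquad M=m\otimes m,\qquad \ell=L+\ell_0P,\qquad W=L+L^T+P\mathsf sP.
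\end{gather*}
Then $x\simeq x^{(K+1)}$, $\|L\|\simeq1$ and $\|m-\bar m\|^2\simeq2(q-\rho_K)$. Let $\mathcal D$ be the set of $d'\in[0,\beta]^N$ with $\|d'-d\|\le2\delta$.

\emph{Step 1.} We show that for $\delta$ small and $K$ large, both in terms of $\eta$ only, w.o.p.\ the relations \eqref{rel} hold up to $\eta$ for all $d_1,\dots,d_n\in\mathcal D$.

By \eqref{fock}, $\|B\ell_0\|=O(N^{-1/2})$ for a matrix $B$ of bounded rank and norm. This gives $W\simeq\ell+\ell^*$. For $F=f'$ or $F=f'^2$, and $B=\diag F(x)$, it also gives $\ell^*B\ell\simeq(\tr B)P+L^TBL$. Gaussian integration by parts shows that $\ip{\xi^r,B\xi^s}\simeq\delta_{rs}EF(X)+\alpha_{Kr}\alpha_{Ks}EF''(X)$. Hence
\[
\ell^*B\ell\simeq EF(X)+EF''(X)\,\bar m\otimes\bar m.
\]
In the same way $MD\ell\simeq m\otimes L^T(ff')(x)\simeq\theta\,m\otimes\bar m$ and $MDM\simeq c_0M$. For $K$ large we may replace $\bar m$ by $m$, which proves the first five relations.

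Next, $\|(D_k-D)M\|\le2\delta$ and $\|(D_k-D)\ell_0\|\le2\delta$. For every $A>0$,
\[
\|(D_k-D)L\|\le2\delta A+\beta\sup_{e}\Big\|\Big(\Big|\sum\nolimits_se_s\xi^s\Big|-A\Big)_+\Big\|,
\]
where $e$ runs over the unit sphere of $\R^K$. By the law of large numbers on a finite net of this sphere, the supremum is $\simeq(E(|Z|-A)_+^2)^{1/2}$, whatever $K$ is. Choosing $A$ large and then $\delta$ small proves the last two relations.

\emph{Step 2.} Condition on the $\xi^s$ in the event of Step 1, and fix $d_1,\dots,d_n\in\mathcal D$. Replace $g$ by $L+L^T+PGP$. Each of the four blocks of $\cA(D_n)\cdots\cA(D_1)$ is then a polynomial in $G$ and the bounded matrices $L+L^T,P,D_1,\dots,D_n$. With $\mathsf s$ in place of $G$, each block has norm at most $C_0\lambda_1^n$, by Lemma \ref{algebra}. By Lemma \ref{strong}, the event that $\|G\|\le3$ and the product has norm above $4C_0\lambda_1^n\le\lambda^n/2$ has probability at most $4e^{-cN}$. The constant $c$ does not depend on $\delta$ or $K$.

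An element $d'\in\mathcal D$ differs from $d$ by more than $\sqrt\delta$ in at most $4\delta N$ coordinates. Round all coordinates of $d'-d$ toward zero to multiples of $\sqrt\delta$. This gives a subset of $\mathcal D$ that is a $\sqrt\delta$-net in the supremum norm, of cardinality at most $e^{\omega(\delta)N}$ for large $N$, where $\omega(\delta)\to0$ as $\delta\to0$. Decrease $\delta$ so that $n\omega(\delta)<c/2$, and take a union bound over $n$-tuples from the net. Passing from the net to $\mathcal D$, and back to $g$, changes the product by at most $C(n)\sqrt\delta$ w.o.p. This is at most $\lambda^n/2$ for $\delta$ small. Finally, w.o.p.\ $\mathcal D$ contains all the vectors allowed in the proposition.
\end{proof}

\section{Computation of the determinant at a stable solution}

We shall count stable solutions by the Kac--Rice formula, as was done for the critical points of TAP free energies in \cite{BM,FMM}. What we gain from stability is that
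\[
p(z)=\det(I-z\cA(D))=\det(I-zDg+z^2bD)
\]
has no zeros in the open unit disc. Its size at $z=1$ can then be bounded by analytic continuation from $z=0$.

For $0<\eps\le1$, call a symmetric matrix $g$ \emph{$\eps$-regular} if $\|g\|\le2+\eps$ and
\[
|\tr \mathcal P(g,D)-\tau(\mathcal P(\mathsf s,D))|\le\eps
\]
for all monomials $\mathcal P$ of degree at most $1/\eps$ and all diagonal $D$ with entries in $[0,\beta]$. The interaction matrix is $\eps$-regular w.o.p. Indeed, for any deterministic sequence of $D$'s the difference tends to $0$ in probability, by asymptotic freeness. On $\{\|g\|\le3\}$ it is a $CN^{-1/2}$-Lipschitz function of $g$ for the Hilbert--Schmidt norm, so deviations have probability $e^{-cN^2}$. A net of $C^N$ matrices $D$ then suffices.

For a solution $m$ put $x=gm-bm$, so that $m=f(x)$, and let $\mu_x$ be the empirical measure of $x$. If $\|g\|\le3$, then $\|x\|\le4\|m\|$ and $\|m-(\tanh h)\mathbf1\|\le4\beta\|m\|$. So $\mu_x$ lies in the weakly compact set
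\[
\mathcal K=\Big\{\mu:\ \int x^2d\mu\le16,\ \int f^2d\mu\ge\frac{\tanh^2h}{(1+4\beta)^2}\Big\}.
\]
On $\mathcal K$ we define the continuous functions
\begin{equation}\label{Qt}
Q=\int f^2d\mu,\qquad \kappa=b-\int f'd\mu=\beta(Q-q),\qquad t=\frac12\Big(\frac1Q\int xf\,d\mu-b\Big),
\end{equation}
and we put
\[
\chi(v)=\int\log(1-vf')\,d\mu+\frac{(b+v)^2}2.
\]
Call $\mu\in\mathcal K$ \emph{admissible} if, along some sequence $N\to\infty$, there are $\eps_N$-regular matrices, with $\eps_N\to0$, and stable solutions for them such that $\mu_x\to\mu$.

\begin{lemma}\label{det}
Let $\mu$ be admissible. Then $t\le1-b$, and there is a number $u=u(\mu)$ with the following properties.
\begin{enumerate}
\item[a)] $u$ has the sign of $-\kappa$, $uf'<1$ holds $\mu$-a.s., and $b+u=\int f'/(1-uf')\,d\mu$.
\item[b)] $u$ is the unique minimizer of $\chi$ on $(-\infty,u_+]$, where $u_+=\max(u,0)$. Moreover $|u|\ge|\kappa|$ and $\chi(0)-\chi(u)\ge\kappa^2/2$.
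\item[c)] Along every sequence as above, $\limsup N^{-1}\log|p(1)|\le\chi(u)$.
\item[d)] If $\kappa=0$, then $\int f'^2d\mu\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a solution $\ip{m,gm}/\|m\|^2=2(b+t(\mu_x))$, which gives $t\le1-b$.

For $c\ge b$ let $p_c$ and $\chi_c$ be defined as $p$ and $\chi$, with $c$ in place of $b$. For small $|z|$, expand $N^{-1}\log p_c(z)$ in traces of monomials. By regularity it converges to $\cL_c(z)=\tau(\log(1-zD\mathsf s+z^2cD))$, where $D$ now has the law of $f'$ under $\mu$ and is free from $\mathsf s$. Put $\mathcal R=(1-zD\mathsf s+z^2cD)^{-1}D$ and $y=\tau(\mathcal R)-c$. Integration by parts for a semicircular variable gives $\tau(F(D)\mathsf s\mathcal R)=z\tau(\mathcal R)\tau(F(D)\mathcal R)$ for bounded $F$. With $w=z^2$, this yields
\begin{equation}\label{dyson}
c+y=\int\frac{f'}{1-wyf'}\,d\mu,\qquad \cL_c'(z)=z(c^2-y^2).
\end{equation}
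The first equation determines $y=y(w)$ as an analytic function near $w=0$. Comparing derivatives, we find
\begin{equation}\label{Lc}
\cL_c(z)=\int\log(1-wyf')\,d\mu+\frac{w(c+y)^2}2.
\end{equation}

By stability, $p(z)=\prod_{i\le2N}(1-\lambda_iz)$ with $|\lambda_i|\le1$. So $N^{-1}\log p$ is analytic in the unit disc, and locally bounded uniformly in $N$. By Vitali's theorem, $\cL_b$ extends to the disc and is the limit there. Since $|1-r\lambda_i|\ge r|1-\lambda_i|$ for $0<r<1$, claim c) follows once we show that $\cL_b(r)\to\chi(u)$ as $r\uparrow1$. Note that $\chi'(v)=b+v-\int f'/(1-vf')\,d\mu$ is strictly concave, with $\chi'(0)=\kappa$ and $\chi''\le1$.

\emph{The case $\kappa>0$.} For $w\in[0,1]$, the function $y\mapsto b+y-\int f'/(1-wyf')\,d\mu$ is concave on $(-\infty,0]$, positive at $0$, and tends to $-\infty$ as $y\to-\infty$. It has exactly one negative zero, which is simple and hence analytic in $w$. So \eqref{Lc} remains valid for $z\in[0,1)$. We take $u=y(1)$. Then $\chi'<0$ on $(-\infty,u)$ and $\chi'>0$ on $(u,0]$.

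\emph{The case $\kappa<0$.} Now \eqref{dyson} reads $y=|\kappa|+\sum_{j\ge1}w^jy^j\int f'^{\,j+1}d\mu$. So the power series $y(w)$ has nonnegative coefficients, and $y(0)>0$. The series $y^2=b^2-\cL_b'(z)/z$ converges for $|w|<1$, and hence so does $y$. By positivity of the coefficients, the expanded equation holds for all $w\in[0,1)$. This forces $wyf'<1$ $\mu$-a.s., so $y$ is bounded on $[0,1)$, and \eqref{Lc} holds for $z\in[0,1)$. Let $u=y(1-)$. Monotone convergence gives a) and $\cL_b(1-)=\chi(u)$. As $w$ runs over $[0,1)$, the point $v=wy(w)$ runs over $[0,u)$, and $\chi'(v)=(w-1)y<0$. By concavity, $\chi'<0$ on all of $(-\infty,u)$.

\emph{The case $\kappa=0$.} Here $y\equiv0$ and $\cL_b(z)=z^2b^2/2$, and we take $u=0$. To prove d), consider
\[
B_c(z)=I-zD^{1/2}gD^{1/2}+z^2cD,
\]
whose determinant is $p_c(z)$. As $B_b(0)=I$ and $p$ has no zeros in $[0,1)$, the matrix $B_b(r)$ is positive definite for $r\in[0,1)$. Fix $c>b$. For $r\in[0,1]$ we have both $B_c(r)\ge r^2(c-b)D$ and $B_c(r)\ge I-3rD$. Together these give $B_c(r)\ge\delta I$, with $\delta>0$ independent of $N$ and $r$. So $B_c(z)^{-1}$, and with it $N^{-1}\log p_c(z)$, is uniformly bounded on a complex neighborhood of $[0,1]$.

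Since $c>\int f'd\mu$, the argument of the first case applies to $p_c$ and gives $\cL_c(1)=\min_{v\le0}\chi_c(v)$. But $p_b(r)\le p_c(r)$ for $r\in[0,1)$. Letting $N\to\infty$, $r\uparrow1$ and $c\downarrow b$, we find $\chi(0)\le\chi(v)$ for all $v\le0$. As $\chi'(0)=0$, it follows that $\chi''(0)=1-\int f'^2d\mu\ge0$. This is d). Strict concavity of $\chi'$ then gives $\chi'<0$ on $(-\infty,0)$.

In all three cases $u$ is the unique minimizer claimed in b). Finally, $\chi''\le1$ gives $|\chi'(v)|\ge|\kappa|-|v|$ between $0$ and $u$, which proves the rest of b).
\end{proof}

\section{Proof of Proposition \ref{count}}

Let $\KL$ denote relative entropy. For admissible $\mu$, the exponent produced by the Kac--Rice formula will be
\[
S(\mu)=-\KL(\mu\,|\,\gamma_Q)+t^2-\frac{b^2}2+\chi(u).
\]
The next lemma holds at all temperatures.

\begin{lemma}\label{entropy}
If $\mu$ is admissible and $\mu\ne\gamma_q$, then $S(\mu)<0$.
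\end{lemma}

\begin{proof}
We may assume that the relative entropy is finite. Let
\begin{equation}\label{J}
J_Q(t)=\int f'(x)\varphi_Q(x-tf(x))\,dx,
\end{equation}
and write $J=J_Q(t)$ and $J_0=J_Q(0)=\beta(1-\Phi(Q))$. These functions are estimated in Lemma \ref{scalar}. By uniqueness of $q$, the difference $Q-\Phi(Q)$ has the sign of $Q-q$, that is, of $\kappa$.

For $v\le\min(u_+,1/\beta)$, the function $\varphi_Q(x-tf(x))(1-vf'(x))$ is nonnegative and has integral $1+(t-v)J$. Let $\pi_v$ be the corresponding probability measure. Expanding $\KL(\mu\,|\,\pi_v)$ with the help of \eqref{Qt} gives the identity
\begin{equation}\label{key}
S(\mu)=-\KL(\mu\,|\,\pi_v)-[\chi(v)-\chi(u)]+\log\big(1+(t-v)J\big)-\frac{(b+t)^2-(b+v)^2}2.
\end{equation}
The bracket is nonnegative, and for $v=0$ it is at least $\kappa^2/2$. If $\kappa\le0$, Jensen's inequality applied to Lemma \ref{det} a) gives
\begin{equation}\label{jensen}
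\frac1{b-\kappa}\ge u+\frac1{b+u}\ge2-b.
\end{equation}

\emph{Case 1: $t\le\min(u_+,1/\beta)$.} Take $v=t$. Then $S\le0$. Equality requires $t=u$ and $\mu=\pi_u$, which says that $X'=x-uf(x)$ has law $\gamma_Q$ under $\mu$. With $y=h+\beta x$ we have $h+\beta X'=y-u\beta\tanh y$. If $0<u\le1/\beta$, this has smaller modulus than $y$ for $y\neq0$. Then $\Phi(Q)<Q$ and $\kappa>0$, contradicting Lemma \ref{det} a). If $u<0$, all these inequalities are reversed, and we again have a contradiction. So $u=0$, $Q=q$ and $\mu=\gamma_q$.

\emph{Case 2: $u_+<t\le1/\beta$.} Take $v=u_+$. Lemma \ref{scalar} c) gives $1+(t-v)J\le(1-vJ_0)/(1-tJ_0)$, so
\begin{equation}\label{case2}
S\le\int_v^t\Big(\frac{J_0}{1-sJ_0}-b-s\Big)ds-[\chi(v)-\chi(u)].
\end{equation}
The integrand is negative when $1/J_0>s+1/(b+s)$. The right side of this inequality is strictly decreasing for $0\le s\le1-b$, and $t\le1-b$. So $S<0$ provided that $1/J_0\ge v+1/(b+v)$. For $\kappa\le0$ this follows from \eqref{jensen}, because $J_0\le\beta(1-Q)=b-\kappa$. For $\kappa>0$ we have $v=0$, and it holds if $J_0\le b$.

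There remains the possibility that $\kappa>0$ and $J_0>b$. Lemma \ref{scalar} b) and d) then give $J_0-b\le\frac38\kappa$ and $J_0^2\le\frac12$. As $\kappa\le b$, we have $tJ_0\le\frac{11}8b(1-b)\le\frac{11}{32}$. Hence
\[
-\log(1-tJ_0)\le tJ_0+\frac{t^2J_0^2}{2(1-tJ_0)}\le tJ_0+\frac8{21}t^2.
\]
By \eqref{case2}, $S\le\frac38\kappa t-\frac5{42}t^2-\frac12\kappa^2<0$.

\emph{Case 3: $t>1/\beta$.} Now $\beta(1-b)>1$. So $\beta>1$ and $1-q=b/\beta<b(1-b)\le1/4$. Lemma \ref{scalar} a) gives
\begin{equation}\label{case3}
J\le b+\frac{|\kappa|+t}{4\min(Q,q)}.
\end{equation}
If $Q\ge2/3$, take $v=0$ to get $S\le\frac38|\kappa|t-\frac18t^2-\frac12\kappa^2<0$.

If $Q<2/3$, then $\kappa<0$, and \eqref{jensen} yields
\[
\frac13<1-Q\le\frac1{\beta(2-b)}<\frac1{1+\beta},\qquad|\kappa|\le\frac1{2-b}-b\le\frac12.
\]
Thus $\beta<2$, $Q>1/2$ and $|\kappa|<1/\beta<t$. Since $|\kappa|\le u$, we may take $v=|\kappa|$. By \eqref{case3}, $J<b+(t+v)/2$, and \eqref{key} gives $S<0$.
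\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Fix a metric for weak convergence on $\mathcal K$. For $\mu\in\mathcal K$, let $\mathcal N(\mu,\delta)$ be the number of stable solutions with $\mu_x$ within $\delta$ of $\mu$ if $g$ is $\delta$-regular, and $0$ otherwise. If $\mu$ is not admissible, then $\mathcal N(\mu,\delta)=0$ for $\delta$ small and $N$ large. Suppose that $\mu$ is admissible, and fix $\eta>0$. By Lemma \ref{det} c), for $\delta$ small and $N$ large each counted solution has $|p(1)|\le e^{N(\chi(u)+\eta)}$.

Solutions correspond to zeros of $x\mapsto x-(g-b)f(x)$, and the Jacobian determinant of this map is $p(1)$. For $\mu_x\in\mathcal K$ and $N$ large, the covariance \eqref{Sigma} with $m=f(x)$ is invertible. So by Sard's theorem these zeros are almost surely nondegenerate. The Kac--Rice formula \cite[Chapter 6]{AW} gives
\begin{equation}\label{KR}
\E\mathcal N(\mu,\delta)\le e^{N(\chi(u)+\eta)}\int\varrho(x)\,\mathbb P\big(x\text{ is counted}\,\big|\,gm=x+bm\big)\,dx.
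\end{equation}
The integral is over those $x$ with $\mu_x\in\mathcal K$ within $\delta$ of $\mu$, and $\varrho(x)$ is the density of $gm$ at $x+bm$. Dropping the last term of \eqref{Sigma} changes $\log\varrho$ by $O(1)$. With $Q$ and $t$ evaluated at $\mu_x$, we thus have
\begin{align*}
\log\varrho(x)&=-\frac N2\log(2\pi Q)-\frac{N\|x+bm\|^2}{2Q}+\frac{N\ip{x+bm,m}^2}{4Q^2}+O(1)\\
&=\sum_i\log\varphi_Q(x_i)+N\Big(t^2-\frac{b^2}2\Big)+O(1).
\end{align*}
For $\delta$ small, evaluating $Q$ and $t$ at $\mu$ instead costs at most $\eta N$. Sanov's theorem and lower semicontinuity of the relative entropy now give
\[
\lim_{\delta\to0}\limsup_{N\to\infty}N^{-1}\log\E\mathcal N(\mu,\delta)\le S(\mu).
\]
By Lemma \ref{entropy}, every $\mu\ne\gamma_q$ therefore has a neighborhood that w.o.p.\ contains $\mu_x$ for no stable solution.

If $a>1$, then $\gamma_q$ is not admissible, by Lemma \ref{det} d), and the same conclusion holds for it. A finite cover of $\mathcal K$ finishes the proof in this case.

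Let $a\le1$. If $\gamma_q$ is admissible, we count near it only the solutions with $\|m-m^{(k)}\|^2>2(q-\rho_k)+\eps$. At $\gamma_q$ we have $Q=q$, $t=u=0$ and $\chi(0)=b^2/2$. So the right side of \eqref{KR} is at most $e^{2\eta N}$ times the probability of this inequality in the model of Lemma \ref{planted}. That probability is at most $Ce^{-N/C}$, where $C$ does not depend on $\eta$ or $\delta$. Choose $\eta<1/(4C)$, and conclude again with a finite cover.
\end{proof}

\section{Proof of Corollary \ref{gibbs}}

Let $R_{12}=N^{-1}\sum_i\sigma^1_i\sigma^2_i$ be the overlap of two replicas. We use two results. By \cite[Theorem 1.1]{KN}, $\E\ip{(R_{12}-q)^2}\le C/N$ uniformly on compact subsets of $\{\beta,h>0,\ a<1\}$. By \cite{CT}, if $\E\ip{(R_{12}-q)^2}\to0$ uniformly for inverse temperatures in some interval $[\beta-\delta,\beta]$, then $\lim_k\limsup_N\E\|\ip\sigma-m^{(k)}\|^2=0$. (For fixed $k$ it makes no difference whether $q$ or $\|m^{(k)}\|^2$ is used in the Onsager term.) Together with \eqref{rate}, they show that $\|\ip\sigma-m^{(\infty)}\|\le r$ with probability tending to $1$. By \eqref{resid}, it remains to prove
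\begin{equation}\label{residual}
\E\|\ip\sigma-f(g\ip\sigma-b\ip\sigma)\|^2\le C/N.
\end{equation}
We follow the cavity argument of \cite[Section 1.7]{Ta}.

Let $\ip{\cdot}_-$ be the Gibbs measure of the first $N-1$ spins with the last spin removed. It is an SK measure at inverse temperature $\beta\sqrt{1-1/N}$. Its value of $q$ differs from ours by $O(1/N)$, since $\Phi'(q)<1$. Put $\dot\sigma=\sigma-\ip\sigma_-$ and
\[
Y=\sum_{j<N}g_{Nj}\ip{\sigma_j}_-,\qquad \dot Y=\sum_{j<N}g_{Nj}\dot\sigma_j,\qquad V_{ll'}=\frac1N\sum_{j<N}\dot\sigma^l_j\dot\sigma^{l'}_j.
\]
The overlap bound gives $\E\ip{V_{12}^2+(V_{11}-1+q)^2}_-\le C/N$.

For complex $\zeta$ with $|\zeta|\le\beta+1$, let $\mathcal E(\zeta)=\ip{e^{\zeta\dot Y}}_--e^{\zeta^2(1-q)/2}$. With respect to the $g_{Nj}$, its mean and variance are
\[
\ip{e^{\zeta^2V_{11}/2}}_--e^{\zeta^2(1-q)/2}\qquad\text{and}\qquad\big\langle e^{(\zeta^2V_{11}+\bar\zeta^2V_{22})/2}(e^{|\zeta|^2V_{12}}-1)\big\rangle_-.
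\]
The $V_{ll'}$ are bounded and $\ip{V_{12}}_-=0$, so a Taylor expansion gives $\E|\mathcal E(\zeta)|^2\le C/N$. By Cauchy's formula, $\Delta=\sum_\pm(|\mathcal E(\pm\beta)|+|\mathcal E'(\pm\beta)|)$ satisfies $\E\Delta^2\le C/N$. With $y=h+\beta Y$,
\[
\ip{\sigma_N}=\frac{\ip{\sinh(y+\beta\dot Y)}_-}{\ip{\cosh(y+\beta\dot Y)}_-},\qquad(g\ip\sigma)_N=Y+\frac{\ip{\dot Y\cosh(y+\beta\dot Y)}_-}{\ip{\cosh(y+\beta\dot Y)}_-}.
\]
The denominator is at least $\cosh y$, by Jensen's inequality. Hence $\ip{\sigma_N}=f(Y)+O(\Delta)$ and $(g\ip\sigma)_N=Y+bf(Y)+O(\Delta)$. Symmetry between the sites gives \eqref{residual}. \qed

\appendix
\section{Appendix}

We collect the estimates on $\Phi$ and on the function $J_Q$ of \eqref{J}.

\begin{lemma}\label{scalar}
Let $\beta,h,Q>0$.
\begin{enumerate}
\item[a)] $J_Q(0)=\beta(1-\Phi(Q))$, $J_Q'(0)=\Phi'(Q)$, and $|J_Q'(t)|<1/(4Q)$ for all $t$.
\item[b)] $b<1$, $-1/3<\theta<a$, and $\Phi'\ge-3/8$ on $[q,\infty)$.
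\item[c)] $J_Q(t)\le J_Q(0)/(1-tJ_Q(0))$ for $0\le t\le1/\beta$.
\item[d)] If $Q>q$ and $J_Q(0)>b$, then $J_Q(0)^2\le1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) We have $f'=\beta(1-f^2)$ and $J_Q'(t)=-\int ff'\varphi_Q'(x-tf)\,dx$. At $t=0$ this equals $E(ff')'(\sqrt QZ)=\Phi'(Q)$. The bound follows from $\int|f|f'dx=1$ and $\sup|\varphi_Q'|=(2\pi e)^{-1/2}/Q<1/(4Q)$.

b) By the Cauchy--Schwarz inequality, $b=E[Zf(X)]/\sqrt q<1$. Also $a-\theta=2\beta E(f^2f')(X)>0$. In $\Phi'(Q)=-\int ff'\varphi_Q'\,dx$, the integrand contributes negatively only where $x<0<f(x)$. Therefore $\Phi'(Q)>-1/(8Q)$. With $s=1-f(\sqrt QZ)^2$, we also have
\[
\Phi'(Q)=\beta^2E(3s^2-2s)\ge\beta^2(1-\Phi(Q))(1-3\Phi(Q)).
\]
If $q\ge3/8$, the first bound gives $\theta>-1/3$. If $q<3/8$, the second gives $\theta\ge b^2(1-3q)/(1-q)\ge-1/5$. For $Q\ge q$ we have $\Phi(Q)\le Q$. So the second bound gives $\Phi'(Q)\ge0$ if $Q\le1/3$, and the first gives $\Phi'(Q)\ge-3/8$ otherwise.

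c) Since $J_Q(0)<\beta$, it suffices to prove $J_Q'(t)\le J_Q(t)^2$ for $0\le t<1/\beta$. Let $\sqrt Q\,V$ be the inverse function of $m\mapsto(\beta^{-1}\operatorname{artanh}m-tm)/\sqrt Q$. Then $V$ is odd, bounded, increasing, and concave on $[0,\infty)$. Put
\[
H=\frac h{\beta\sqrt Q},\qquad\omega(y)=\varphi_1(y-H)+\varphi_1(y+H),\qquad\Omega(r)=\int_0^r\omega.
\]
The substitution $f(x)=\sqrt Q\,V(y)$ gives
\begin{equation}\label{JV}
J_Q(t)=\int_0^\infty V'\omega,\qquad J_Q'(t)=-\int_0^\infty VV'\omega'.
\end{equation}
By concavity, $V(y)=\int\min(y,r)\,\nu(dr)$ on $[0,\infty)$ for a finite measure $\nu$. Hence $J_Q(t)=\int\Omega\,d\nu$ and $J_Q'(t)=\iint k\,d\nu\,d\nu$, where the symmetric kernel $k$ is given by
\[
k(r,r')=\Omega(r)-\frac r2\big(\omega(r)+\omega(r')\big),\qquad r\le r'.
\]
The function $(\log\omega)'=H\tanh(Hy)-y$ is concave on $[0,\infty)$ and vanishes at $0$. So there is $y_0\ge0$ such that $\omega$ is increasing on $[0,y_0]$ and log-concave on $[y_0,\infty)$. It follows that the hazard rate $\eta=\omega/(1-\Omega)$ is increasing. For $r\le r'$ we get $\Omega(r)\le\int_0^r\eta\le r\eta(r)\le r\eta(r')$. Therefore both $r\omega(r)$ and $r\omega(r')$ are at least $\Omega(r)(1-\Omega(r'))$. This gives $k(r,r')\le\Omega(r)\Omega(r')$, as required.

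d) Take $t=0$ in \eqref{JV}. If $H\le1$, then $\omega$ is decreasing and $\Phi'(Q)\ge0$. So $Q\mapsto J_Q(0)$ is nonincreasing for $Q\ge h^2/\beta^2$. As $J_Q(0)>J_q(0)$, we must have $q<h^2/\beta^2$. We may thus replace $Q$ by $\min(Q,h^2/\beta^2)$ and assume that $H\ge1$. The function $s\mapsto EV'(Z+s)$ is decreasing for $s\ge0$, so $EV(Z+H)\ge H\,EV'(Z+H)=HJ_Q(0)$. By Bessel's inequality,
\[
1\ge\frac{\Phi(Q)}Q=EV(Z+H)^2\ge\big(EV(Z+H)\big)^2+\big(EZV(Z+H)\big)^2\ge(H^2+1)J_Q(0)^2.\qedhere
\]
\end{proof}

\end{document}
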